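\documentclass[leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\varkappa}
\newcommand{\id}{\mathrm{id}}
\newcommand{\az}{\mathrm{az}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\mm}{\mathsf m}
\newcommand{\rr}{\mathsf r}
\newcommand{\ee}{\mathsf e}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
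\DeclareMathOperator{\adj}{adj}

\begin{document}
\title[Continuation beyond blow-up]{Continuation beyond blow-up for the 2D Boussinesq equations and application to the 3D axisymmetric Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth finite-energy data for the unforced inviscid Boussinesq system in $\R^2$, with or without a stable background stratification, whose solution blows up at a time $T$ and continues on a longer interval $[0,T_1]$. The continuation belongs to $W^{1,q}$ for all $2\le q<\infty$, hence to $C^\alpha$ for all $\alpha<1$. It is smooth away from one moving point, where the density fails to be Lipschitz at every time of $[T,T_1]$. It conserves energy, has a flow of homeomorphisms, and is a strong limit of classical solutions. The same holds for the 3D Euler equations in $\R^3$, with a circle in place of the point. As a consequence, the lifespan of classical solutions is discontinuous in the $H^\infty$ topology.
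\end{abstract}
\maketitle

\section{Introduction and Result}
The inviscid Boussinesq equations for the velocity $u$ and the density $\rho$ of a planar fluid are
\begin{equation}\label{B}
\de_tu+u\cdot\nabla u+\nabla p=-\rho e_2,\qquad \de_t\rho+u\cdot\nabla\rho=0,\qquad \Div u=0,\qquad x\in\R^2 .
\end{equation}
We consider perturbations of the rest state with density $\bar\rho=-\nu x_2$, $\nu\ge0$, which is stably stratified when $\nu>0$. Away from the axis, axisymmetric solutions of the Euler equations
\begin{equation}\label{E}
\de_tu+u\cdot\nabla u+\nabla p=0,\qquad \Div u=0,\qquad x\in\R^3,
\end{equation}
obey a system of the same type, with the squared angular momentum in the role of $-\rho$.

For both systems, Bianchini, Hientzsch and Iandoli \cite{BHI} proved that the gradient of the transported quantity can inflate in $L^\infty$ in arbitrarily short time. Behind their result lies the question whether this gradient can become infinite when the data are smooth. It was answered affirmatively in 2026 \cite{OAI,CHX,SWZ,BCH}. This raises the next question: \emph{what does the fluid do after the singular time?}

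In gas dynamics, a shock that has formed develops into a piecewise smooth solution. To our knowledge, nothing comparable was known for a smooth solution of \eqref{B} or \eqref{E}. The general ways of passing a singular time, through measure-valued solutions \cite{DM} or convex integration \cite{W}, give up regularity altogether. There is also a reason to expect the worst. The known interior singularities consist of infinitely many nested unstable layers whose growth rates tend to infinity, so a fixed time interval after the blow-up contains arbitrarily many growth times. We prove that all these layers can nevertheless remain coherent.

\subsection*{Notation and convention}
\begin{itemize}
\item $H^\infty=\bigcap_mH^m$. A dot is a time derivative. We write $C^iE=C^i([0,1];E)$ and $\|\eta\|_m=\|\eta\|_{C^2H^m}$.
\item $(\nabla X)_{ik}=\de_kX_i$, and $\adj$ is the adjugate matrix. In the plane, $\curl$ and $\times$ are scalar valued. In $\R^3$, $r$ is the distance to the $x_3$-axis and $e_r,e_\az$ are the radial and azimuthal unit vectors.
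\item To a large parameter $\La$ we associate
\[P=e^{\La^{3/2}},\qquad \ell=e^{-\La^2},\qquad \eps=e^{-\La^3}.\]
Thus $\ell P^C$ and $\eps^{1/2}(P/\ell)^C$ tend to zero for each fixed $C$.
\item The positive constants $c,C,c_m,C_m$ may depend on orders of differentiation and of expansion, but not on $\La$. We write $f\sim g$ if $cg\le f\le Cg$. The symbol $o(1)$ refers to $\La\to\infty$.
\end{itemize}

\subsection*{Main Results}
\begin{Thm}[Continuation beyond blow-up for the Boussinesq system]\label{thm1}
Let $\nu\ge0$. There are times $0<T<T_1$, a weak solution $(u,\rho)$ of \eqref{B} on $[0,T_1]\times\R^2$ and a particle trajectory $x_*(t)$ with the following properties.
\begin{enumerate}
\item[(i)] $(u,\rho-\bar\rho)\in C([0,T);H^\infty)$.
\item[(ii)] For every $t\in[T,T_1]$, $\rho(t)$ is not Lipschitz in any neighborhood of $x_*(t)$.
\item[(iii)] $(u,\rho-\bar\rho)\in C([0,T_1];W^{1,q})$ for all $2\le q<\infty$. Off the curve $x=x_*(t)$, the solution is $C^1$ in time and $C^\infty$ in space.
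\item[(iv)] There are classical solutions, with $(u^j,\rho^j-\bar\rho)\in C([0,T_1];H^\infty)$, that converge to $(u,\rho)$ in the spaces of (i) and (iii). Their flows converge uniformly to a flow of area-preserving homeomorphisms, which transports $\rho$. The energy is constant on $[0,T_1]$.
\end{enumerate}
\end{Thm}
Here the energy is $\int(\frac12|u|^2+x_2\rho)$ if $\nu=0$, and $\frac12\int(|u|^2+\nu^{-1}|\rho-\bar\rho|^2)$ if $\nu>0$.

\begin{Thm}[Continuation beyond blow-up for the Euler equations]\label{thm2}
There are times $0<T<T_1$, an axisymmetric weak solution $u$ of \eqref{E} on $[0,T_1]\times\R^3$ and a circle $\mathcal C(t)$ moving with the fluid, with the following properties.
\begin{enumerate}
\item[(i)] $u\in C([0,T);H^\infty)$.
\item[(ii)] For every $t\in[T,T_1]$, $u(t)$ is not Lipschitz near any point of $\mathcal C(t)$.
\item[(iii)] $u\in C([0,T_1];W^{1,q})$ for all $2\le q<\infty$. Off $\mathcal C(t)$, it is $C^1$ in time and $C^\infty$ in space.
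\item[(iv)] There are solutions $u^j\in C([0,T_1];H^\infty)$ that converge to $u$ in the spaces of (i) and (iii). Their flows converge uniformly to a flow of volume-preserving homeomorphisms. Energy and helicity are constant on $[0,T_1]$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{cor}
The following hold for \eqref{B}, with any $\nu\ge0$, and for \eqref{E}.
\begin{enumerate}
\item[(a)] For every $M>1$ there is an $H^\infty$ datum with finite lifespan $T^*$ that is the $H^\infty$ limit of data with lifespan at least $MT^*$.
\item[(b)] There is a solution, continuous in time with values in $W^{1,q}$ for all $2\le q<\infty$, that is not Lipschitz at any time of an initial interval and then becomes $H^\infty$.
\end{enumerate}
\end{Cor}

\begin{Rmk}
The continuation lies far above the Onsager threshold $C^{1/3}$ of \cite{CET}. We do not prove that it is unique in any class, nor that it extends to all times. The initial velocity is in $H^\infty$ but is not claimed to have compact support.
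\end{Rmk}

\subsection*{Comparison with the recent literature on ill-posedness}
Mild ill-posedness of \eqref{B} for bounded vorticity and density gradient is due to Elgindi and Masmoudi \cite{EM}. The strong form is in \cite{BHI}, which builds on \cite{ES}. See also \cite{BL} for \eqref{E}, and \cite{BM} for non-existence in $H^2$ near stable stratification. These results concern borderline norms. Corollary \ref{cor}(a) is a failure of continuity in the strongest Sobolev topology: a smooth perturbation, as small as we like, postpones the singularity by a definite time.

\subsection*{Comparison with the recent literature on finite-time blow-up}
Blow-up was first obtained for $C^{1,\alpha}$ data \cite{El,EP} and for smooth data with a boundary \cite{CH}. C\'ordoba and Mart\'inez-Zoroa \cite{CM} introduced cascades of oscillating layers for forced equations, and Alp\"oge and Buckmaster \cite{AB} reached smooth forces. Unforced blow-up from smooth data was proved for \eqref{E} in \cite{OAI} (see also \cite{Z,ABC}), for \eqref{B} on the torus by Chen, Hou and Xiang \cite{CHX}, and for axisymmetric flows by Shao, Wei and Zhang \cite{SWZ}, who also announce the case of \eqref{B} in the plane. The result closest to ours is that of Bang, Cheskidov and Hou \cite{BCH}. In an annular cylinder, their solution has a $W^{1,q}$ limit at the singular time, which is smooth off a circle. All these theorems stop at the singular time.

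Our proof is self-contained, but its framework comes from these works. The idea of \cite{OAI} is to correct each oscillation by a two-point problem in time, which is coercive under a one-sided bound on the pressure Hessian, and to preserve that bound with a one-sided wave profile. The same bound appears in Brenier's least action principle \cite{Br}. Nonlinear corrections in Lagrangian variables, the comparison argument for the wave amplitude, and the use of a time at which the shear of a wave returns to zero are found in \cite{CHX,SWZ,BCH}. The amplitude equation belongs to short-wave stability theory \cite{LH}.

The new point is that we solve every two-point problem on \emph{the same} interval $[0,1]$. Each layer must then keep the right sign of its pressure Hessian, and a controlled size, long after it has amplified the next one. We achieve this with three packets per step. The first grows so much that all later layers stay aligned with it until time $1$. The second is tuned so that the shear of the third has a \emph{double} zero. The third then restores the starting configuration, with the large parameter raised to a high power.

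\subsection*{Plan of the paper}
Section \ref{s2} derives the amplitude equation and states Proposition \ref{packet}, which realizes its solutions by exact flows. Section \ref{s3} contains the three-packet step. Proposition \ref{packet} is proved in Section \ref{s4}. These three sections treat both systems at once. The main results are proved in Sections \ref{s5} and \ref{s6}.

\section{Derivation of the Leading Order Model}\label{s2}
\subsection{Lagrangian formulation}
We look for maps $X(t,a)$, $0\le t\le1$, $a\in\R^d$, with
\begin{equation}\label{Lag}
\ddot X-\Theta(a)F(X)=-\nabla p(t,X),\qquad \det\nabla X=1,\qquad X(0)=\id ,
\end{equation}
in one of two cases.
\begin{itemize}
\item[(B)] $d=2$, $F=e_2$, and $\Theta=\nu a_2+\Theta_c$ with $\Theta_c\in C_c^\infty$ and $0\le\nu\le\frac1{16}$. We set $y=a$ and $R=1$.
\item[(E)] $d=3$, and $\Theta=\Theta_c\in C_c^\infty(\{\frac12<r<\frac32\})$ is axisymmetric with $0\le\Theta\le1$. The field $F$ is a fixed smooth multiple of $e_r$ that depends only on $r$, equals $r^{-3}e_r$ for $\frac14\le r\le2$, and vanishes for small and large $r$. Maps and vector fields are \emph{meridional}, that is, they commute with the orthogonal maps fixing $e_3$. We identify them with their (axial, radial) components, and set $y=(a_3,(r(a)^2-1)/2)$ and $R=r(X)$. The volume element is $dy$ times the element of angle.
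\end{itemize}
For any map $X$, set $A=A[X]=\ddot X-\Theta F(X)$ and
\begin{equation}\label{defE}
\cE(X)=\Big(\det\nabla X-1,\ \sum_i\nabla A_i\times\nabla X_i\Big),\qquad
\cH=-\Theta\nabla F(X)-\nabla X^{-T}\nabla A^T .
\end{equation}
The second component of $\cE$ is $\curl(\nabla X^TA)$, so the first two equations in \eqref{Lag} say that $\cE(X)=0$. In that case $\cH=\nabla^2p(X)-\Theta\nabla F(X)$ is symmetric. Let $\bar h(X)$ be the supremum of $e\cdot\cH e$ over all $t$, $a$ and unit vectors $e$, and let
\[S_m(X)=2+\|X-\id\|_m+\|\Theta_c\|_{H^m}.\]
A \emph{solution} is a solution of \eqref{Lag} with all $S_m(X)$ finite. It is \emph{controlled} if
\begin{equation}\label{ctrl}
\bar h(X)\le\tfrac12,\qquad \|X-\id\|_{C^2L^\infty}+\|\nabla\dot X(0)\|_{L^\infty}\le\tfrac1{100}.
\end{equation}
For a controlled solution and $y$ near $0$, the $2\times2$ matrix $\Phi=\de_yX$ has determinant $1/R$, and $F(X)=R^{-3}e_2$.

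\subsection{The Leading Order Model}
A \emph{material vector} is $\tau=\Phi v$ with a constant label $v\in\R^2\setminus\{0\}$. Its \emph{strength} $\ka=\ka(\tau)=-v\cdot\nabla_y\Theta$ is independent of time. So is $R\det(Y,\tau)$ for any second material vector $Y$. Differentiating \eqref{Lag} along $v$ gives
\begin{equation}\label{jac}
\ddot\tau+\cH\tau=-\ka R^{-3}e_2 .
\end{equation}
We will displace the particles by $\eps f(\psi/\eps)\sigma\tau$, where $f$ is periodic and the phase $\psi$ is constant along $v$. At leading order, $(\de_t^2+\cH)(\sigma\tau)$ must be orthogonal to $\tau$. By \eqref{jac}, this is the Leading Order Model
\begin{equation}\label{LOM}\tag{LOM}
\frac{d}{dt}\big(|\tau|^2\dot\sigma\big)=\ka R^{-3}\tau_2\,\sigma,\qquad \sigma(0)=0 .
\end{equation}
With $n=\tau/|\tau|$, the function $z=|\tau|\sigma$ solves
\begin{equation}\label{W}
\ddot z=Wz,\qquad W=|\dot n|^2-n\cdot\cH n=\frac{\de_t^2|\tau|}{|\tau|}+\frac{\ka R^{-3}\tau_2}{|\tau|^2}.
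\end{equation}
If $X$ is controlled, then $W\ge-\frac12$. We always take $\dot\sigma(0)>0$, unless $\sigma\equiv0$. Comparison with $\sin(t/\sqrt2)$ then shows that
\begin{equation}\label{mono}
z>0\quad\text{and}\quad\dot z>0\qquad\text{on }(0,1].
\end{equation}
Suppose that $\ka\ne0$ at $y=0$, and let $\iota$ be its sign. We take $\psi=\iota\det(y,v)$, with Eulerian gradient $\xi=\iota R(\tau_2,-\tau_1)$. Then \eqref{jac} and \eqref{LOM} give
\begin{equation}\label{pi}
(\de_t^2+\cH)(\sigma\tau)=\frac{\pi\,\xi}{|\xi|^2},\qquad \pi=R\big(\iota\ka R^{-3}\sigma\tau_1-2\iota\dot\sigma\det(\tau,\dot\tau)\big).
\end{equation}
The sign of the function $\pi$ decides whether the oscillation preserves the upper bound on $\cH$.

\begin{Def}
A material vector $\tau=\Phi v$ at $y=0$ is \emph{$\La$-admissible} if there are $\frac12\le t_a<t_b\le1$ and $\mu>0$ such that:
\begin{enumerate}
\item[(A1)] $|v|$, $|v|^{-1}$, $|\ka|^{-1}$ and $\mu$ are at most $P$;
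\item[(A2)] $\ka R^{-3}\tau_2/|\tau|^2-|\ddot\tau|/|\tau|\ge\mu^2$ on $[t_a,t_b]$, and $\mu(t_b-t_a)\ge4\La^4$;
\item[(A3)] on $[t_a,1]$, $\tau_1>0$ and the slope $\phi=\tau_2/\tau_1$ satisfies $|\phi|+(t-t_a)|\dot\phi|\le\frac1{10}$.
\end{enumerate}
We write $t_c=(t_a+t_b)/2$.
\end{Def}

\begin{Lem}\label{sign}
Let $X$ be controlled with $S_6(X)\le P$, let $\tau$ be $\La$-admissible with $\La$ large, and put $b=|\tau|^2\dot\sigma$. Then, at $y=0$ and for $t\ge t_c$,
\[
|b(t_a)|\le e^{-\La^4}z(t),\qquad |\dot\sigma|\le|\ka|\sigma/|\tau|,\qquad \pi\ge0 .
\]
\end{Lem}
\begin{proof}
By (A2), $W\ge\mu^2$ on $[t_a,t_b]$, so $z(t_c)\ge\cosh(2\La^4)z(t_a)$. The comparison used for \eqref{mono} gives $\dot z(0)\le3z(t_a)$. Integrating \eqref{LOM}, we find $|b(t_a)|\le P^Cz(t_a)$, which proves the first bound. Integrating from $t_a$ and using (A1), (A3) and \eqref{mono}, we get $|b(t)|\le|\ka|(t-t_a)z(t)$. This proves the second bound. Finally $\det(\tau,\dot\tau)=\tau_1^2\dot\phi$, so $\pi/R\ge|\ka|R^{-3}\sigma\tau_1-2|b||\dot\phi|\ge|\ka|z(0.9-0.2)$.
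\end{proof}

\begin{Prop}[Insertion of a packet]\label{packet}
There are constants $c_m$ and, for $k\ge6$, numbers $m(k)\ge6$ and $\La(k)$ with the following property. Let $\La\ge\La(6)$ and let $X$ be a controlled solution with $S_{m(6)}(X)\le P$. Let $\tau$ be $\La$-admissible, and let $\sigma$ solve \eqref{LOM} at $y=0$ with $0\le\sigma(1)\le P$. Then there is a solution $\wt X$ with the same $\Theta$, depending continuously on $\sigma(1)$ in the norm $\|\cdot\|_6$, such that:
\begin{enumerate}
\item[(a)] $\bar h(\wt X)\le\bar h(X)+e^{-\La}$, and $S_m(\wt X)\le(S_m(X)/\eps)^{c_m}$ for all $m\ge6$.
\item[(b)] $\|\wt X-X\|_{C^2(L^2\cap L^\infty)}\le\eps^{1/2}$, and $\|\nabla\wt X-\nabla X\|_{C^2L^q}\le P^C\ell^{2/q}$ for $2\le q\le\infty$.
\item[(c)] At $y=0$, the material vector $Y$ with label $v'$ becomes
\[\wt Y=Y+\sgn(\ka)R\det(Y,\tau)\,\sigma\tau+O(|v'|\eps^{1/2})\qquad\text{in }C^2([0,1]).\]
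\item[(d)] If $\La\ge\La(k)$ and $S_{m(k)}(X)\le P$, then the $C^2H^k$ norms of $\wt X-X$ on $[0,t_a]\times\R^d$ and on $[0,1]\times\{|y|>\ell\}$ are at most $\eps^{1/2}$.
\end{enumerate}
\end{Prop}

\section{Estimates on the Leading Order Model}\label{s3}
In this section everything is evaluated at $y=0$, and $B=\exp(\La^{1/4})$.

\begin{Def}\label{prep}
A solution $X$ is \emph{$\La$-prepared} if both inequalities in \eqref{ctrl} hold with a margin $1/\La$, if $S_{m(6)}(X)\le\exp(\La^{5/4})$ and $|\Phi|+|\dot\Phi|\le B$, and if the following holds. There are material vectors $N,\tau$, times $\frac12\le t_a<t_b<t_*$, and numbers $\delta,\Delta$ with $\La^{-1100}\le|\delta|,\Delta\le\La^{-900}$. With the notation
\[s=(t-t_*)/\Delta,\qquad {}'=d/ds,\qquad \langle h,k\rangle=(h,\delta k),\]
they satisfy:
\begin{enumerate}
\item[(P1)] $R(t_*)^{-3}\delta\Delta^2\ka(\tau)=1$ and $|\ka(N)|\le\La^{-1/4}|\ka(\tau)|$. The range $-2\sqrt\La\le s\le\sqrt\La$ lies in $[t_b,1]$. On it, the components $(h,k)$ of $N$ and $\tau$ are within $\La^{-1/4}$ of $(1,0)$ and $(1,1)$ respectively, in $C^2$ with respect to $s$. At $s=-\sqrt\La$, $(N_1/\tau_1)'\le\La^{-30}$.
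\item[(P2)] $t_*-t_a\le\La^{100}\Delta$, and $\tau$ satisfies (A2) with $1\le\mu\le B$ and $\mu(t_b-t_a)\ge\La^{40}$. On $[t_a,1]$, $\tau_1\ge1/B$ and $|\phi|+(t-t_a)|\dot\phi|\le\frac1{20}-\frac1\La$.
\item[(P3)] The solution of \eqref{LOM} for $\tau$ satisfies $\sigma(1)\le\exp(\La^{5/4})\sigma(t_*)$.
\end{enumerate}
\end{Def}

\begin{Prop}\label{step}
Let $X$ be $\La$-prepared, with $\La$ large, and set $\hat\La=\La^{10^4}$. One can insert three packets, with parameters $\La,\La^3,\La^9$ and with intervals (A2) starting no earlier than $t_a$, so that the resulting solution is $\hat\La$-prepared. Its times satisfy $t_*-\sqrt\La\,\Delta<\hat t_a<\hat t_*<t_*$.
\end{Prop}

The proof occupies the rest of the section. We first dispose of the size conditions. By Proposition \ref{packet}(a),(b),(d), the three packets use less than $1/\La-1/\hat\La$ of the margins. They raise $S_{m(6)}$ to at most $e^{C\La^3}$, $e^{C\La^9}$ and $e^{C\La^{27}}$. Hence the size hypothesis of Proposition \ref{packet} holds each time, and so do the conditions in the first sentence of Definition \ref{prep} for $\hat\La$. All labels used below have length between $B^{-C}$ and $B^C$, and (A1) will always hold. The errors in Proposition \ref{packet}(c) are therefore $O(e^{-\La^2})$ in $C^2$. This is smaller than any power of $B^{-1}$ or $e^{-\sqrt\La}$, so we omit these errors from the formulas.

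Let $I=[-\sqrt\La,\sqrt\La]$, and let $t_e$ be the time $s=\sqrt\La$. For a material vector $Y=\langle h,k\rangle$ with $\ka(Y)=c_Y\ka(\tau)$, put $\mm=|Y|^2$. By (P1), a positive solution $\zeta$ of \eqref{LOM} for $Y$ satisfies
\begin{equation}\label{slow}
(\mm\zeta')'=c_Y\varrho\,k\,\zeta,\qquad \varrho=R(t_*)^3R^{-3}=1+o(1)\quad\text{for }|s|\le2\sqrt\La .
\end{equation}
For $\rr=\mm\zeta'/\zeta$, this and \eqref{mono} give
\begin{equation}\label{ric}
\rr'=c_Y\varrho\,k-\rr^2/\mm,\qquad \zeta'/\zeta\ge-|Y|'/|Y| .
\end{equation}

\subsection{The first packet}
By (P2), $\tau$ is $\La$-admissible. Let $\zeta_1$ be its amplitude, with $\zeta_1=1$ at $s=0$. Starting \eqref{ric} at $s=-2\sqrt\La$, where $\rr\ge-o(1)$, we find $\rr=1+o(1)$ on $I$. Hence
\begin{equation}\label{z1}
\zeta_1'=(1+o(1))\zeta_1,\qquad \zeta_1''=(1+o(1))\zeta_1\qquad\text{on }I .
\end{equation}
Since $\sgn\ka(\tau)\,R\det(N,\tau)\sim|\delta|$, (P3) allows us to insert a packet along $\tau$ that replaces $N$ by $N+\zeta_1\tau$. It leaves $\tau$ unchanged.

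Let $s_m$ be a minimum point of $q=N_1/\tau_1+\zeta_1$ on $I$. Then $\zeta_1(s_m)=o(1)$, so $s_m\to-\infty$. Either $s_m$ is interior or $s_m=-\sqrt\La$, and in both cases (P1) gives $0\le q'(s_m)\le2\ee$, where $\ee=\La^{-30}$. Put $q_0=q(s_m)-\ee=1+o(1)$ and
\[U=\langle h_2,k_2\rangle=N+(\zeta_1-q_0)\tau .\]
This is a material vector of the new solution, with $c_U=-1+o(1)$. On $I$,
\begin{equation}\label{U}
h_2=(q-q_0)\tau_1\ge\ee/2,\qquad (h_2,k_2)=(\zeta_1,\zeta_1-1)+o(1+\zeta_1),
\end{equation}
and the second formula may be differentiated twice.

We call a vector \emph{aligned} if on $[t_e,1]$ it has the form $\mathsf a(t)(\tau+E(t))$, with $\mathsf a>0$ and
\[\mathsf a^{-1}+|E|+|\dot E|\le B^Ce^{-\sqrt\La/2},\qquad |\dot{\mathsf a}|\le B^C\mathsf a .\]
The vector $U$ is aligned, with $\mathsf a=\zeta_1$. Indeed, $|\tau|\zeta_1$ is increasing, $\zeta_1(t_e)\ge e^{\sqrt\La/2}$, $|\tau|\le B^C$, and $|\dot\zeta_1|\le B^C\zeta_1$ by Lemma \ref{sign}. Alignment is preserved by adding $\tau$. It is also preserved by linear combinations with coefficients between $B^{-C}$ and $B^C$ and logarithmic derivatives at most $B^C$. We will use two facts.
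\begin{enumerate}
\item[(F1)] On $[t_e,1]$, an aligned vector has first component at least $e^{\sqrt\La/3}$, and its slope is within $e^{-\sqrt\La/3}$ of that of $\tau$ in $C^1$. If it is admissible and $|c_Y|\le C$, Lemma \ref{sign} gives $|\dot\zeta|\le e^{-\sqrt\La/4}\zeta$ there.
\item[(F2)] Suppose that $h\sim\zeta_1$ and $|k|\le Ch$ on $[1,\sqrt\La]$, and that $|c_Y|+|\rr(1)|\le C$. Then $|\zeta'|\le Cse^{-s/2}\zeta$ on that interval. Indeed, \eqref{slow} and \eqref{mono} give $|\mm\zeta'|\le Cs|Y|\zeta$.
\end{enumerate}

\subsection{The second packet}
Let $s_1=s_m+\sqrt\ee$. On $[s_m,s_1]$ we have $|q''|\le1$, so $|U|\sim\ee$. Also $k_2=-1+o(1)$ and $|U''|\le C$ there. Hence $U$ satisfies (A2) on this interval with $\mu=c/(\ee\Delta)$, and the product of $\mu$ and the time length is $c\La^{15}\ge4(\La^3)^4$. On $I$ the slope of $U$ obeys $|\phi|+|\phi'|\le C|\delta|\ee^{-2}$. With (F1) and (P2), this gives (A3). So $U$ is $\La^3$-admissible.

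Let $\zeta_2$ be its amplitude, with $\zeta_2=1$ at $s=0$. We claim that
\begin{equation}\label{z2}
\begin{aligned}
&\zeta_2\le Ce^{cs}\ \text{ and }\ |\zeta_2'|\le C\ee^{-2}\ \text{ on }[s_m,-1],\qquad \zeta_2'\ge0\ \text{ on }[s_1,-1],\\
&|\zeta_2'|\le C\ \text{ on }[-2,\sqrt\La],\qquad \zeta_2\sim1\ \text{ from }s=-2\text{ up to }t=1 .
\end{aligned}
\end{equation}
On $[-3,1]$ we have $\mm\sim1$, so \eqref{ric} gives $|\rr|\le C$ on $[-2,1]$. With (F2) and (F1), this proves the second line. On $[s_m,-1]$ we have $\mm\le1$ and $(\mm\zeta_2')'\ge\zeta_2/2$. By Lemma \ref{sign}, $|\mm\zeta_2'|$ at $s_m$ is much smaller than $\int_{s_m}^{s_1}\zeta_2$. Thus $\zeta_2'\ge0$ on $[s_1,-1]$. It follows that $\zeta_2'(s)\ge\zeta_2(s-1)/2$ for $s_1+1\le s\le-1$, and so $\zeta_2(s+2)\ge\frac32\zeta_2(s)$ for $s_1\le s\le-3$. On $[s_m,s_1]$, \eqref{mono} gives $\zeta_2\le C\zeta_2(s_1)$. This proves the exponential bound. Integrating \eqref{slow} then gives $|\mm\zeta_2'|\le C$, and $\mm\ge\ee^2/4$ completes the proof of \eqref{z2}.

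We have $\sgn\ka(U)\,R\det(\tau,U)\sim|\delta|$. So for $0\le\beta\le\beta_1$, with an absolute constant $\beta_1$ fixed below, we can insert a packet along $U$ that replaces $\tau$ by
\[V=\langle h_3,k_3\rangle=\tau+\beta\zeta_2U .\]
It leaves $U$ unchanged, and $c_V=1$. By Proposition \ref{packet}(d), $V=\tau$ for $s\le s_m$, up to an omitted error. On $I$, $h_3\ge\frac12$.

\subsection{A double zero of the shear}
Let $\zeta_3$ be the amplitude of $V$ in the solution just obtained. It is positive by \eqref{mono}.

\begin{Lem}\label{double}
There are $\beta\sim1$ and $s_0\in[-C,-c]$ such that $\zeta_3'\ge0$ on $I$ and
\[\zeta_3'(s_0)=0,\qquad k_3(s_0)=0,\qquad k_3'(s_0)\sim1 .\]
\end{Lem}
\begin{proof}
Let $\rr$ refer to $V$. For $s\le-C\log(2+\beta)$, \eqref{z2} shows that $k_3$ and $\mm$ lie in $[0.9,1.1]$, so $\frac12\le\rr\le2$ on that part of $I$. If $\beta=0$, this holds on all of $I$. In general $k_3\le2$ for $s\le-1$, and $k_3\le2-c\beta$ on $[-2,-1]$. Hence \eqref{ric} gives
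\[\rr(-1)\le C\log(2+\beta)-c\beta .\]
Fix $\beta_1$ so that the right side is negative. The function $\beta\mapsto\min_I\rr$ is continuous by Proposition \ref{packet}, so it vanishes for some $\beta\in(0,\beta_1)$. Let $s_0\ge-C$ be a minimum point.

By \eqref{U}, $k_3\ge\frac12$ on $[-c,\sqrt\La]$ for a small $c$. There $\rr'>0$ at any zero of $\rr$, which is incompatible with $\rr\ge0$. So $s_0\le-c$ is an interior minimum, and \eqref{ric} gives $k_3(s_0)=0$ and $k_3'(s_0)\ge0$. The vanishing of $k_3$ forces $\beta\ge c$. By \eqref{slow} and \eqref{z2}, $\zeta_2$, $h_3$ and $k_3$ are bounded in $C^2$ on each fixed compact interval.

It remains to bound $k_3'(s_0)$ from below. Suppose that it tends to zero along a sequence $\La\to\infty$. Along a subsequence, $s_0\to\bar s<0$ and $\beta\zeta_2$ converges in $C^1_{\rm loc}(\R)$ to a positive function $\zeta$, with
\[(e^{2s}\zeta')'=(1-e^s)\zeta,\qquad \zeta'\ge0\ \text{ for }s\le0 .\]
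The function $\varpi=\zeta'/\zeta$ solves $\varpi'=e^{-2s}-e^{-s}-2\varpi-\varpi^2$. Therefore $\varpi''<-2(1+\varpi)\varpi'$ for $s<0$. If $\varpi'\ge0$ at some $s<0$, then $\varpi'$ is positive and decreasing at all earlier times, which contradicts $\varpi\ge0$. So $\varpi'<0$, and $\log((1-e^s)\zeta)$ is strictly concave on $s<0$.

The limit of $k_3$ is $1-(1-e^s)\zeta$. It vanishes at $\bar s$ together with its derivative, so by concavity it is positive for $s<\bar s$. Since $0\le\rr\le C$ on $[s_0-1,s_0]$, we have $\zeta_3\sim\zeta_3(s_0)$ there. Hence $\int_{s_0-1}^{s_0}\varrho k_3\zeta_3>0$ for large $\La$. By \eqref{slow} this integral equals $-(\mm\zeta_3')(s_0-1)\le0$, a contradiction.
\end{proof}

Fix this $\beta$. The vector $V$ is aligned. It inherits (A2) from $\tau$, with $\mu/2$ in place of $\mu$. On $[s_m,\sqrt\La]$ its slope obeys $|\phi|+|\phi'|\le C|\delta|\ee^{-2}$, by \eqref{z2}. With (P2) and (F1), it follows that $V$ is $\La^9$-admissible.

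Normalize $\zeta_3(s_0)=1$ and write $x=s-s_0$. By \eqref{slow} and Lemma \ref{double},
\begin{equation}\label{z3}
\zeta_3-1=\gamma x^3+O(x^4)\quad\text{for }0\le x\le c,\qquad \gamma\sim1,
\end{equation}
and this may be differentiated twice. Since $\zeta_3$ is nondecreasing on $I$, (F2) and (F1) give $|\zeta_3'|\le C$ on $[s_0,\sqrt\La]$ and
\begin{equation}\label{z3late}
\zeta_3-1\sim1\qquad\text{from }x=c\text{ up to }t=1 .
\end{equation}

\subsection{The third packet}
We have $h_2k_3-k_2h_3=1+o(1)$ on $I$. So the numbers $\gamma_1=\gamma h_3(s_0)$ and $\gamma_2=-k_2(s_0)$ are both $\sim1$. Set
\[x_*=\hat\La^{-1000},\qquad x_a=\hat\La^{-25}x_*,\qquad \lambda=\gamma_1^2\gamma_2^{-1}\hat\La^2x_*^4 .\]
Insert a packet along $V$ that replaces $U$ by $U+\lambda^{-1}\zeta_3V$. Its amplitude is positive and at most a power of $\La$. The new solution has the material vector
\[Y=\langle h,k\rangle=(\zeta_3-1)V+\lambda U,\qquad c_Y=-1+o(1).\]
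For $0\le x\le c$, \eqref{z3} gives
\begin{equation}\label{Y}
h=\gamma_1x^3+O(x^4+\lambda),\qquad k=-\gamma_2\lambda+O(x^4+\lambda x).
\end{equation}
For $j=1,2$, the $j$-th derivatives of the errors are $O(x^{4-j}+\lambda)$. Note that $\lambda/x^3\le C\hat\La^{-900}$ for $x\ge x_a$. Define
\[\hat\tau=\frac{Y}{\gamma_1x_*^3},\qquad \hat N=\frac{V}{h_3(s_0)},\qquad \hat\delta=-\frac{\gamma_2\lambda\,\delta}{\gamma_1x_*^3}=-\gamma_1\hat\La^2x_*\delta .\]
Let $\hat t_a,\hat t_b,\hat t_*$ be the times $x=x_a,2x_a,x_*$, and define $\hat\Delta$ by the first identity in (P1). Then $\hat\Delta=(1+o(1))\Delta x_*/\hat\La$. So $|\hat\delta|$ and $\hat\Delta$ lie in the required range, and the times are ordered as claimed.

\emph{Verification of (P1).} The new range of slow times is contained in $|x/x_*-1|\le3\hat\La^{-1/2}$. There, by \eqref{Y}, the new components of $\hat\tau$ are $(x/x_*)^3+O(\hat\La^{-2})$ and $1+O(\hat\La^{-2})$. Since $k_3=O(x)$, those of $\hat N$ are $1+O(x_*)$ and $O(\hat\La^{-2})$. The first two derivatives in the new slow time are $O(\hat\La^{-1})$. Moreover $\ka(\hat N)/\ka(\hat\tau)=O(x_*^3)$. Finally $(\log(h_3/h))'=O(1)-(3+o(1))/x<0$, so $\hat N_1/\hat\tau_1$ is decreasing.

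\emph{Verification of (P2).} On $[x_a,2x_a]$, the two terms in (A2) are $\sim\lambda x^{-6}\Delta^{-2}$ and $O(x^{-2}\Delta^{-2})$. Since $\lambda x^{-4}\ge c\hat\La^2$, we may take $\hat\mu=c\sqrt\lambda\,x_a^{-3}/\Delta$. This gives $\hat\mu(\hat t_b-\hat t_a)\ge c\hat\La^{51}$. Also $\hat t_*-\hat t_a\le2\hat\La\hat\Delta$. For the slope there are three ranges.
\begin{itemize}
\item On $[x_a,c]$, \eqref{Y} gives $h\sim x^3$ and $|\phi|+x|\phi'|\le C|\delta|$.
\item From $x=c$ to $s=\sqrt\La$, \eqref{z3late} gives $h\sim h_3$, and $|k|+|h'|+|k'|\le Ch_3$. So $|\phi|+x|\phi'|\le C\sqrt\La|\delta|$.
\item On $[t_e,1]$, $Y$ is aligned by \eqref{z3late}. By (F1) and $\hat t_a>t_a$, the quantity in (P2) is at most $\frac1{20}-\frac1\La+2e^{-\sqrt\La/3}\le\frac1{20}-\frac1{\hat\La}$.
\end{itemize}
In all three ranges $\hat\tau_1\ge c\hat\La^{-75}$. This proves (P2). In particular $\hat\tau$ is $\hat\La$-admissible.

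\emph{Verification of (P3).} Let $\zeta$ and $\rr$ refer to $Y$. On $[x_*,c]$ we have $\mm\sim x^6$ and $\rr'\le C(\lambda+x^4)-\rr^2/\mm$. Applying \eqref{z1} to the new data gives $\zeta'/\zeta\le2\hat\La/x_*$ at $x_*$, that is, $\rr\le C\sqrt\lambda\,x_*^3$. For a large constant $C_1$, the increasing function $C_1(\sqrt\lambda\,x^3+x^5)$ is therefore an upper barrier for $\rr$. Hence $\log\zeta$ increases on $[x_*,c]$ by at most
\[C\big(\sqrt\lambda\,x_*^{-2}+|\log x_*|\big)\le C\hat\La .\]
At later times $|Y|\ge c$, and Lemma \ref{sign} gives $|\dot\zeta|/\zeta\le C|\ka(\tau)|\le C\La^{3300}\le\hat\La$. This proves (P3), and Proposition \ref{step}.\qed

\section{Remainder estimates}\label{s4}
We now prove Proposition \ref{packet}. For any map $X$, write
\[J=\det\nabla X,\qquad K=\adj\nabla X,\qquad [X]_m=2+\|X-\id\|_{C^2W^{m,\infty}}+\|\Theta_c\|_{W^{m,\infty}}.\]
We call $X$ \emph{coercive} if $|J-1|+|\dot J|\le\frac14$ and $\bar h(X)\le1$. Let $\cY_m$ be the space of pairs $(\Div f,\curl g)$ with $f\in C^2H^m$ and $g\in C^0H^m$, with the quotient norm. If $f$ and $g$ are only in $C^2L^2$ and $C^0L^2$, but $\Div f\in C^2H^{m-1}$ and $\curl g\in C^0H^{m-1}$, then the pair is still in $\cY_m$, by the Helmholtz decomposition. We use the identity
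\begin{equation}\label{pot}
\cE(X+\eta)-\cE(X)=\Big(\Div\int_0^1\adj\nabla(X+\varsigma\eta)\,\eta\,d\varsigma,\ \ \curl\big(\nabla(X+\eta)^T(A[X+\eta]-A)-\nabla A^T\eta\big)\Big).
\end{equation}
Its linear part is
\[\cL_X\eta=\big(\Div K\eta,\ \curl\nabla X^T(\ddot\eta+\cH\eta)\big).\]

\subsection{The two-point problem}
\begin{Lem}\label{lin}
Let $X$ be coercive, $m\ge0$, $G=(G_1,G_2)\in\cY_m$ and $\eta_*\in H^m$. Suppose that $G_1(0)=0$ and $G_1(1)=\Div K(1)\eta_*$. Then there is a unique $\eta\in C^2L^2$ with $\cL_X\eta=G$, $\eta(0)=0$ and $\eta(1)=\eta_*$. It satisfies
\[\|\eta\|_m\le[X]_{m+1}^{C_m}\big(\|G\|_{\cY_m}+\|\eta_*\|_{H^m}\big).\]
\end{Lem}
\begin{proof}
Subtract $t\eta_*$, and then $K^{-1}\nabla\Delta^{-1}G_1$. This reduces the problem to $\eta_*=0$ and $G=(0,\curl g)$. Consider the fields $\eta\in H^1_0((0,1);L^2)$ with $\Div K\eta=0$. For such a field $\eta'$, we have $\nabla X\,K\eta'=J\eta'$. So testing the second equation against $K\eta'$ leads to the bilinear form
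\[\iint\big(\dot\eta\cdot\de_t(J\eta')-J\eta'\cdot\cH\eta\big)\,da\,dt .\]
By the Poincar\'e inequality on $(0,1)$, its value at $\eta'=\eta$ is at least $\frac12\iint|\dot\eta|^2$. The Lax--Milgram theorem gives a unique solution, with a polynomial bound in $H^1_tL^2$.

Put $\omega=K\eta$ and let $\mathbb P$ be the Leray projector. The equation expresses $\mathbb PJ^{-1}\nabla X^T\nabla X\,\ddot\omega$ in terms of $\omega$, $\dot\omega$ and $g$. This operator on divergence-free fields is $C^2$ in time and bounded below by $[X]_1^{-C}$. Hence $\omega\in C^2L^2$, which proves the case $m=0$. For $m\ge1$, differentiate in $a$ by difference quotients. A derivative of order $m$ solves the same problem. The commutators are divergences and curls of terms with at most $m-1$ derivatives of $\eta$, so induction applies.
\end{proof}

\begin{Lem}\label{nonlin}
For $m\ge6$ there is $C_m$ with the following property. Let $X$ be coercive with $J=1$ at $t=0,1$. Suppose that $M\ge[X]_{m+1}$ and $\|\cE(X)\|_{\cY_m}\le M^{-3C_m}$. Then there is exactly one $\eta$ with
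\[\cE(X+\eta)=0,\qquad \eta(0)=\eta(1)=0,\qquad \|\eta\|_m\le M^{-2C_m}.\]
It satisfies $\|\eta\|_m\le M^{C_m}\|\cE(X)\|_{\cY_m}$ and depends continuously on $X$.
\end{Lem}
\begin{proof}
Let $\mathcal R(\eta)=\cE(X+\eta)-\cE(X)-\cL_X\eta$. By \eqref{pot}, it is the divergence and curl of $L^2$ fields that are at least quadratic in $\eta$. By \eqref{defE}, it contains only one space derivative of $\eta$ and $\ddot\eta$, and its first component contains no time derivative. Since $H^{m-1}$ is an algebra,
\[\|\mathcal R(\eta)-\mathcal R(\eta')\|_{\cY_m}\le M^C(\|\eta\|_m+\|\eta'\|_m)\|\eta-\eta'\|_m\]
on the unit ball. The first component of $\mathcal R(\eta)$ vanishes whenever $\eta$ does. By Lemma \ref{lin}, the map $\eta\mapsto-\cL_X^{-1}(\cE(X)+\mathcal R(\eta))$ is a uniform contraction of the stated ball.
\end{proof}
In case (E), uniqueness shows that meridional data give meridional solutions in both lemmas. The next estimate is polynomial and loses no derivative, however unstable the flow is.

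\begin{Lem}\label{reg}
Let $m\ge6$, and let $X$ be coercive with $\cE(X)=0$, $X(0)=\id$ and $S_m(X)<\infty$. Then
\[S_{m+1}(X)\le\big(S_m(X)+\|X(1)-\id\|_{H^{m+1}}+\|\Theta_c\|_{H^{m+1}}\big)^{C_m}.\]
\end{Lem}
\begin{proof}
Apply $\de^\alpha$, $|\alpha|=m$, to $\cE(X)=0$. All terms with $m+1$ space derivatives of $X$ are contained in $\cL_X\de^\alpha X$. The remaining terms are of two kinds. The first kind consists of Jacobians and of brackets $\nabla f_1\times\nabla f_2$ in which at least two factors are differentiated. Each is a divergence or a curl. Both it and its potential are products with at most $m$ derivatives on each factor, so they are in $L^2$ by Sobolev embedding. The second kind is $\curl\nabla X^Tg$, where $g=\de^\alpha(\Theta F(X))-\Theta\nabla F(X)\de^\alpha X\in C^0H^1$.

Thus $\cL_X\de^\alpha X$ is polynomially bounded in $\cY_1$. Since $\de^\alpha X\in C^2L^2$ vanishes at $t=0$, Lemma \ref{lin} with $m=1$ gives the claim.
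\end{proof}

\subsection{The profile and the final configuration}
From now on $X,\tau,\psi,\xi$ are as in Proposition \ref{packet}, and $\sigma_*=\sigma(1)$. Each estimate below uses finitely many derivatives of $X$ and $\Theta$, which we assume to be bounded by $P$. This defines $m(k)$.

Let $\chi(y)\in[0,1]$ be a cutoff at scale $\ell$, equal to $1$ near $0$ and supported in $|y|<\ell$. Let $f$ be a smooth odd $2\pi$-periodic function with
\begin{equation}\label{f}
f'(0)=1,\qquad -\ell\le f'\le1,\qquad \|f\|_{C^m}\le C_m\ell^{-m}.
\end{equation}
For instance, $f'$ can be a multiple of a bump of width $\ell$, minus its mean. Let $\mathcal F$ be a periodic primitive of $f$.

Let $\Psi$ be the time-one map, in the variable $y$, of the Hamiltonian $\pm\eps^2\sigma_*\chi\mathcal F(\psi/\eps)$. The sign is chosen so that the leading term of the vector field is $\eps\sigma_*\chi fv$. In case (E) the angle is kept fixed. Then $\Psi$ preserves volume. We will find $\wt X$ with $\wt X(1)=X(1)\circ\Psi$.

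Treat $\theta=\psi/\eps$ as an independent variable. Since $v\cdot\nabla\psi=0$, the lifted vector field in $(y,\theta)$ is a polynomial in $\eps$ without constant term, and its $C^1$ norm is at most $\eps(P/\ell)^C$. So $X(1)\circ\Psi$ is the value at $\theta=\psi/\eps$ of a smooth function of $(\eps,a,\theta)$, with Taylor series
\[X(1)+\sum_{j\ge1}\eps^j\eta_j^*(a,\theta),\qquad \eta_1^*=\sigma_*\chi f\tau(1).\]
Coefficients and Taylor remainders are supported in $|y|\le\ell$, with derivatives bounded by $(P/\ell)^C$. Volume is preserved also when $\psi/\eps$ is shifted by a constant. Hence this function satisfies the volume constraint identically in $\theta$. Also, for every $m$,
\begin{equation}\label{term}
\|X(1)\circ\Psi-\id\|_{H^m}\le S_m(X)\,\eps^{-C_m}.
\end{equation}

Let $w(t)$ be the continuous weight that equals $1$ on $[t_b,1]$, equals $e^{-\mu(t_b-t)}$ on $[t_c,t_b]$, and is constant on $[0,t_c]$. That constant is at most $e^{-2\La^4}$.

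\begin{Lem}\label{ode}
For $|y|\le\ell$, the solution of $\ddot z-Wz=g$, $z(0)=0$, $z(1)=z_*$ satisfies
\[|z|+|\dot z|+|\ddot z|\le P^Cw(t)\big(|z_*|+\sup|g/w|\big).\]
The same holds for derivatives in $y$ and $\theta$, with the corresponding derivatives of $z_*$ and $g$ included on the right.
\end{Lem}
\begin{proof}
We have $W\ge-\frac12$, and $|W(t,y)-W(t,0)|\le\ell P^C\le1$. So (A2) gives $W-(\dot w/w)^2\ge-1$. Subtracting $z_*$ times a cutoff supported in $[1-1/P,1]$, where $w\sim1$, we may assume $z_*=0$. For $\omega=z/w$, multiplication by $z/w^2$ gives
\[\int_0^1\Big(\dot\omega^2+\big(W-(\dot w/w)^2\big)\omega^2\Big)dt=-\int_0^1\frac gw\,\omega\,dt .\]
The Poincar\'e inequality yields $|\omega|\le C\sup|g/w|$. The equation bounds $\ddot z$, and interpolation on intervals of length $1/P$ bounds $\dot z$. For derivatives, differentiate the equation and use induction.
\end{proof}
Extend $\sigma$ to $|y|\le\ell$ by solving \eqref{LOM} with $\sigma(1,y)=\sigma_*$. By Lemma \ref{ode}, $\sigma$ and its derivatives are bounded by $P^Cw$. In particular $|\pi|\le P^Cw$ and $|\nabla_y\pi|\le P^C$. With Lemma \ref{sign} and \eqref{f}, this gives
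\begin{equation}\label{key}
\chi f'\pi\ge-\ell P^C\qquad\text{for all }t\in[0,1]\text{ and all }y,\theta .
\end{equation}

\subsection{Expansion to all orders}
For a function $Z(t,a,\theta)$, evaluation at $\theta=\psi/\eps$ replaces $\nabla$ by $\nabla+\eps^{-1}\nabla\psi\,\de_\theta$. Both components of $\cE$ are affine along rank-one directions. So $\cE$ becomes $\cE(Z)+\eps^{-1}\cE^1(Z)$, where
\[\cE^1(Z)=\Big(\nabla\psi\cdot\adj(\nabla Z)\,\de_\theta Z,\ \ \nabla\psi\times\big(\nabla Z^T\de_\theta A[Z]-\nabla A[Z]^T\de_\theta Z\big)\Big).\]
The linearization of $\cE^1$ at $X$ is
\[\cL^1\eta=\de_\theta\big(\xi\cdot\eta,\ \nabla\psi\times\nabla X^T(\ddot\eta+\cH\eta)\big).\]
Its second component is $\de_\theta\big(\tau\cdot(\ddot\eta+\cH\eta)\big)$ times $\pm1$ in case (B), and times $\pm re_\az$ in case (E). In case (E), second components are always azimuthal, by symmetry.

Insert $Z=X+\sum_{j\ge1}\eps^j\eta_j$. The orders $\eps^0$ and $\eps^j$ give
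\begin{equation}\label{rec}
\cL^1\eta_1=0,\qquad \cL^1\eta_{j+1}+\cL_X\eta_j+\cQ_j(\eta_1,\dots,\eta_j)=0,
\end{equation}
where $\cQ_j$ collects the nonlinear terms. We impose $\eta_j(0)=0$ and $\eta_j(1)=\eta_j^*$. Write $\eta=\overline\eta+\eta^\circ$, where $\overline\eta$ is the mean in $\theta$.

We solve \eqref{rec} in the order $\eta_1^\circ,\overline\eta_1,\eta_2^\circ,\overline\eta_2,\dots$, with the following bounds. Each $\overline\eta_j$ satisfies $\|\overline\eta_j\|_m\le(P/\ell)^C$. Each $\eta_j^\circ$ is supported in $|y|\le\ell$, and its derivatives, with at most two in time, are bounded by $(P/\ell)^Cw(t)$. We start with $\eta_1^\circ=\chi f\sigma\tau$, which solves the first equation by \eqref{LOM}.

\emph{Mean part.} The mean of \eqref{rec} is $\cL_X\overline\eta_j=-\overline{\cQ_j}$. In $\cQ_j$, the field $\eta_j$ occurs only in the bilinear terms of $\cE^1$, paired with $\eta_1$. Every term of $\cE^1$ has a factor differentiated in $\theta$. Hence $\overline\eta_j$ occurs only in $\theta$-derivatives of periodic functions, and $\overline{\cQ_j}$ does not depend on it.

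The identity \eqref{pot} holds with the extended gradient, and averaging removes its outer $\theta$-derivatives. So $\overline{\cQ_j}$ is bounded by $(P/\ell)^C$ in $\cY_m$. The compatibility conditions of Lemma \ref{lin} hold, because the values prescribed at $t=0$ and $t=1$ satisfy the volume constraint. That lemma gives $\overline\eta_j$.

\emph{Oscillating part.} Each term of $\cL_X\eta_j^\circ+\cQ_j^\circ$ contains a factor that is a derivative of some $\eta_i^\circ$. So it has the stated support and carries the weight $w$. After integration in $\theta$, the first equation determines $\xi\cdot\eta^\circ_{j+1}$. It contains no time derivative, so the result is $C^2$ in time, and it has the prescribed values at $t=0,1$ by the same compatibility. For the remaining component $z=n\cdot\eta^\circ_{j+1}$, the second equation has the form $\ddot z-Wz=g$. Lemma \ref{ode} completes the induction.

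\subsection{Proof of Proposition \ref{packet}}
For an integer $L$, let $X^L$ be the value at $\theta=\psi/\eps$ of $X+\sum_{j\le L}\eps^j\eta_j$ plus $t$ times the Taylor remainder of the final configuration. Then $X^L(0)=\id$ and $X^L(1)=X(1)\circ\Psi$.

By \eqref{rec}, the residual before evaluation is $O(\eps^L(P/\ell)^C)$, with its derivatives in $a$ and $\theta$. Its mean has this size in $\cY_m$, by Taylor expansion of the potentials in \eqref{pot}. Its oscillating part, after evaluation, is a difference of elements of $\cY_m$ and is supported in $|y|\le\ell$. For such elements the $\cY_m$ norm is controlled by the $H^{m-1}$ norms; in the plane this uses that they have integral zero. Hence, for $\La$ large depending on $L$ and $m$,
\begin{equation}\label{res}
\|\cE(X^L)\|_{\cY_m}\le\eps^{L-m},\qquad [X^L]_{m+1}\le\eps^{-m-2}.
\end{equation}

Next we compute the matrix $\cH$ of $X^L$. Let $\eta_1^\theta=\de_\theta\eta_1=\chi f'\sigma\tau$. Up to errors $O(\eps(P/\ell)^C)$,
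\begin{equation}\label{grad}
\nabla X^L=(I+\eta_1^\theta\otimes\xi)\nabla X,\qquad 
\nabla A[X^L]=\nabla A+\big(\ddot\eta_1^\theta-\Theta\nabla F(X)\eta_1^\theta\big)\otimes\nabla\psi .
\end{equation}
Since $\xi\cdot\eta_1^\theta=0$, the inverse of $I+\eta_1^\theta\otimes\xi$ is $I-\eta_1^\theta\otimes\xi$. By \eqref{defE} and \eqref{pi}, the transpose of the new matrix is
\[\cH-(\ddot\eta_1^\theta+\cH\eta_1^\theta)\otimes\xi=\cH-\chi f'\pi\,\frac{\xi\otimes\xi}{|\xi|^2},\]
up to an error of the same size. So \eqref{key} gives $\bar h(X^L)\le\bar h(X)+\ell P^C$. With \eqref{res}, this shows that $X^L$ is coercive.

Fix a large absolute integer $L_0$. Apply Lemma \ref{nonlin} to $X^{L_0}$, with $m=6$ and $M=\eps^{-8}$. We obtain $\wt X$ with $\cE(\wt X)=0$ and $\|\wt X-X^{L_0}\|_6\le\eps$. It has the same endpoints as $X^{L_0}$ and depends continuously on $\sigma_*$.

The bound on $\bar h(\wt X)$ follows. The first identity in \eqref{grad} holds in $C^2(L^2\cap L^\infty)$, and $\eta_1^\theta$ is bounded by $P^C$ and supported in a set of measure $C\ell^2$. This gives (b). Evaluating it at $y=0$, where $\chi f'=1$, gives (c). We also have $S_6(\wt X)\le S_6(X)+\eps^{-6}$. Lemma \ref{reg} and \eqref{term} now show, by induction on $m$, that $\wt X$ is smooth and satisfies (a), with constants $c_m$ depending only on $m$.

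To prove (d), apply Lemma \ref{nonlin} with $m=k$ to $X^L$, where $L\ge L_0$ is large depending on $k$. The resulting solution is within $\eps^{L_0-6}$ of $X^{L_0}$ in $\|\cdot\|_6$. By uniqueness it equals $\wt X$. So it suffices to estimate $X^L-X$. Its mean part is $O(\eps(P/\ell)^C)$ in $C^2H^k$, and so is the Taylor remainder. Its oscillating part vanishes for $|y|>\ell$ and is $O(\eps^{-k}(P/\ell)^Ce^{-2\La^4})$ for $t\le t_a$. This proves (d).\qed

\section{Proof of Theorem \ref{thm1}}\label{s5}
The first two subsections apply to both cases (B) and (E).

\subsection{The starting solution}
\begin{Lem}\label{base}
Let $\La$ be large. Suppose that $\|\Theta_c\|_{W^{m,\infty}}\le\La^{C_m}$ and $\|\Theta_c\|_{H^m}\le e^{C_m\La}$ for all $m$, and that
\[\nabla_y\Theta(0)=-\La^{4000}e_2,\qquad \bar h(\id)\le\tfrac14,\qquad \|\cE(\id)\|_{\cY_6}\le e^{-\La/3}.\]
Then there is a $\La$-prepared solution.
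\end{Lem}
\begin{proof}
Lemma \ref{nonlin}, applied to $\id$, gives $X$ with $\|X-\id\|_6\le e^{-\La/4}$ and $X(1)=\id$. Lemma \ref{reg} gives $S_m(X)\le e^{C_m\La}$. Take
\[\delta=\La^{-1000},\qquad N=\Phi e_1,\qquad \tau=\Phi(1,\delta),\qquad t_*=1-2\sqrt\La\,\delta .\]
Define $\Delta=(1+o(1))\delta$ by (P1). Let $t_b=t_*-2\sqrt\La\Delta$, $t_a=t_b-\La^{50}\Delta$ and $\mu=1/(2\Delta)$. Since $\Phi=I+O(e^{-\La/4})$ in $C^2$, (P1) and (P2) hold. By \eqref{ric}, $\sigma(1)\le e^{C\sqrt\La}\sigma(t_*)$, which is (P3).
\end{proof}

\subsection{Passage to the limit}\label{limit}
Start from Lemma \ref{base} and apply Proposition \ref{step} repeatedly. We obtain controlled solutions $X^j$, $j\ge0$, all defined on $[0,1]$. Let $\La_j$ be the parameter of the packet added to $X^j$, and let $P_j,\ell_j,\eps_j$ be the associated numbers. Then $\La_{j+1}\ge\La_j^3$. The times $t_a$ of the successive prepared solutions increase, and the times $t_*$ decrease. They have a common limit $T\in(\frac12,1)$.

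Fix $m\ge6$ and let $\alpha_j=\La_j^{-1}\log S_m(X^j)$. Proposition \ref{packet}(a) gives $\alpha_{j+1}\le c_m(1+\alpha_j\La_j^{-2})$. So $\alpha_j$ is bounded, that is,
\begin{equation}\label{tame}
S_m(X^j)\le e^{C_m\La_j}.
\end{equation}
For each $k$, Proposition \ref{packet}(d) therefore applies to all large $j$. It follows that $X^j-\id$ converges to some $X-\id$ in $C^2([0,t];H^k)$ for each $t<T$, and in $C^2H^k(\{|y|>c\})$ for each $c>0$. By (b), it also converges in $C^2W^{1,q}$ for $2\le q<\infty$.

Each $X^j(t)$ is a proper local diffeomorphism, hence a diffeomorphism. We have $|(X^{j+1})^{-1}-(X^j)^{-1}|\le P_j^C\eps_j^{1/2}$. So $X(t)$ is a volume-preserving homeomorphism, and a diffeomorphism away from $y=0$.

\emph{Eulerian fields.} Suppose that $g^j$ is $\dot X^j$, or one of the fields built from $\Theta$ and $X^j$ that are introduced below, and let $G^j=g^j\circ(X^j)^{-1}$. Volume preservation gives
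\[\|G^{j+1}-G^j\|_{L^q}\le\|g^{j+1}-g^j\|_{L^q}+\|\nabla G^j\|_{L^\infty}\|X^{j+1}-X^j\|_{L^q}.\]
The same inequality applies to $\nabla G^j$, with $g^j$ replaced by $\nabla g^j\adj\nabla X^j$. By (b) and \eqref{tame}, uniformly in time,
\begin{equation}\label{eul}
\|G^{j+1}-G^j\|_{L^\infty}\le\eps_j^{1/3},\qquad \|G^{j+1}-G^j\|_{W^{1,q}}\le P_j^C\ell_j^{2/q}.
\end{equation}
For each finite $q\ge2$, these bounds are summable.

\emph{The singularity.} Let $\Theta^j=\Theta\circ(X^j)^{-1}$, and let $D_j(t)$ be $|\nabla\Theta^j|$ at the position of a particle with $y=0$. Suppose that $X^j$ is one of the prepared solutions. At the time $s=-\sqrt{\La_j}$, which precedes $T$, (P1) gives
\[D_j\ge|\ka(\tau)|/|\tau|\ge\La_j .\]
Moreover, $D_j$ is a constant multiple of $R|\Phi e_1|$. The material vector $\Phi e_1$ has strength zero. By \eqref{jac}, its length $z$ satisfies $\ddot z\ge-z/2$, and $\dot z/z\ge-\frac1{10}$ at $t=0$ by \eqref{ctrl}. Riccati comparison gives $\dot z/z\ge-1$ on $[0,1]$. Hence $D_j(t)\ge c\La_j$ for \emph{all} $t\in[T,1]$.

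By \eqref{tame} and \eqref{eul}, $\|\nabla^2\Theta^j\|_{L^\infty}\le e^{C\La_j}$ and $\|\Theta\circ X^{-1}-\Theta^j\|_{L^\infty}\le2\eps_j^{1/3}$. Take a difference quotient of step $\ell_j$ at the particle, in the direction of $\nabla\Theta^j$. For $\Theta\circ X^{-1}$ it equals $D_j(t)+o(1)$. Therefore
\begin{equation}\label{sing}
\Theta\circ X^{-1}(t)\text{ is not Lipschitz near any point of }X(t,\{y=0\}),\qquad T\le t\le1 .
\end{equation}

\subsection{Conclusion}
The scaling $(u,\rho)\mapsto(\varsigma u,\varsigma^2\rho)(\varsigma t,x)$ allows us to assume $\nu\le\frac1{16}$. Let $\chi_0\in C_c^\infty((-1,1);[0,1])$ be even and equal to $1$ near $0$. Set
\[\Theta_c=\vartheta(a_2)\chi_0(e^{-\La}a_1),\qquad \vartheta(x)=-c_0\chi_0(x)\tanh(gx),\qquad c_0g=\La^{4000}+\nu .\]
Here $c_0$ is a small constant such that $\vartheta'\le\frac1{16}$. The matrix $\cH$ of $\id$ is $\nabla\Theta\otimes F$, so $\bar h(\id)\le\frac14$. Since $\vartheta$ is odd, it has a compactly supported primitive $\Pi$. The field $\Theta e_2$ is a gradient minus $\Pi\,\de_1[\chi_0(e^{-\La}a_1)]\,e_1$, and the latter has $H^6$ norm at most $\La^Ce^{-\La/2}$. So Lemma \ref{base} applies.

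The pairs $u^j=\dot X^j\circ(X^j)^{-1}$, $\rho^j=-\Theta^j$ are classical solutions of \eqref{B} on $[0,1]$. Here $(\rho^j-\bar\rho)\circ X^j=\nu(X^j_2-a_2)-\Theta_c$, so \eqref{eul} applies to $u^j$ and to $\rho^j-\bar\rho$. Their limit is a weak solution. The convergence proved in Section \ref{limit} gives (i), (iii) and (iv), with $T_1=1$ and $x_*(t)=X(t,0)$. In particular, energy conservation passes to the limit. Property (ii) is \eqref{sing}.\qed

\section{Continuation for the 3D Euler equations with swirl}\label{s6}
\subsection{Proof of Theorem \ref{thm2}}
We use case (E), with $\Theta=\Gamma^2$ and
\[\Gamma=\gamma(r)\chi_0(e^{-\La}a_3),\qquad \gamma(r)=c_0\chi_0(4(r-1))\big(1-\tanh(g(r-1))\big),\qquad 2c_0^2g=\La^{4000}.\]
We have $\de_r\Theta\le Cc_0^2$ and $|\de_3\Theta|\le Ce^{-\La}$. So $\bar h(\id)\le\frac14$ if $c_0$ is small. Put $\Pi(r)=-\int_r^\infty\gamma(\varsigma)^2\varsigma^{-3}d\varsigma$, which is constant near the axis and vanishes for $r\ge\frac54$. The field $\Theta F$ is a gradient minus $\Pi\,\de_3[\chi_0(e^{-\La}a_3)^2]\,e_3$, and the latter has $H^6$ norm at most $\La^Ce^{-\La/2}$. So Lemma \ref{base} and Section \ref{limit} apply.

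For an axisymmetric field, the Euler equations state that $ru_\az$ is transported, and that the meridional acceleration is $-\nabla p+(ru_\az)^2r^{-3}e_r$. By \eqref{ctrl}, the support of $\Theta$ stays in the region where $F=r^{-3}e_r$. Hence
\[u^j=\big(\dot X^j+\Gamma\,r(X^j)^{-1}e_\az\big)\circ(X^j)^{-1}\]
solves \eqref{E} and belongs to $C([0,1];H^\infty)$. Its flow is $X^j$ followed by the rotation through the angle $\int_0^t\Gamma\,r(X^j)^{-2}dt'$, and these angles converge uniformly.

Section \ref{limit} gives (i), (iii) and (iv), with $T_1=1$ and $\mathcal C(t)=X(t,\{y=0\})$. Energy and helicity pass to the limit because $u^j\to u$ in $C([0,1];H^1)$. Finally $(ru_\az)^2=\Theta\circ X^{-1}$, so \eqref{sing} gives (ii).\qed

\subsection{Proof of Corollary \ref{cor}}
Let $T^*=\min\{T,(T_1-T)/M\}$, and take as datum the solution at time $T-T^*$. By (i), (ii) and uniqueness of classical solutions, its lifespan is $T^*$. By (iv), the classical approximations at that time converge to it in $H^\infty$, and their lifespans exceed $T_1-T\ge MT^*$. This proves (a). For (b), replace $t$ by $T_1-t$ and $u$ by $-u$.\qed

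\end{document}
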